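\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage[linktocpage]{hyperref}

\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Kb}{\overline K}
\newcommand{\hh}{\hat h}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\pp}{\mathfrak p}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\mult}{mult}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Lehmer's Problem for Drinfeld Modules]{Lehmer's Problem for Drinfeld Modules:\\ A Sharp Bound in Finite Characteristic}
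\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Lehmer's conjecture for all Drinfeld modules of rank two and finite characteristic over a global function field: a non-torsion point of degree $D$ has canonical height at least $c/D$, with no logarithmic loss. The same bound holds in every rank as soon as there is one place of supersingular reduction. In both cases, $D$ may be measured over the infinite extension generated by the torsion prime to the characteristic. We also prove the conjecture, with an explicit constant, for the universal $\F_q[T]$-module of characteristic $(T)$ in every rank. These results follow from a Lehmer inequality for inseparable polynomials. The conjecture remains open in generic characteristic, and for general modules of rank at least three.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

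Lehmer's problem \cite{Lehmer} asks whether every nonzero algebraic number of degree $D$ which is not a root of unity has height at least $c/D$, for an absolute constant $c>0$. Dobrowolski \cite{Dobrowolski} proved this up to a power of $\log D$, and Laurent \cite{Laurent} did the same for elliptic curves with complex multiplication. The question makes sense for every canonical height; see \cite[Conjecture 3.25]{Silverman}. Over a function field it is trivial for the Weil height, because $D$ times the height is an integer. This argument is not available for the canonical height of a Drinfeld module $\phi$ over a function field $K$. Denis \cite{Denis} introduced this height and proposed that there should be a constant $c>0$ such that
\begin{equation}\label{eq:lehmer}
 \hh_\phi(x)\geq \frac{c}{[K(x):K]}\qquad\text{for every non-torsion point } x\in\Kb .
\end{equation}
The conjecture is considered in both generic and finite characteristic in \cite{GhiocaLocal}.

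Most of the literature concerns generic characteristic. Denis proved a bound of Dobrowolski type for the Carlitz module. Demangos \cite{Demangos} and Bosser and Galateau \cite{BG} obtained such bounds for modules with complex multiplication or with many supersingular primes, and \cite{BG} also contains a bound which is polynomial in the degree for arbitrary modules. Points in abelian extensions were studied by David and Pacheco \cite{DP} and by Bauch\`ere \cite{Bauchere}, and the dependence on $\phi$ by Ingram \cite{Ingram}. The closest earlier work is due to Ghioca \cite{GhiocaLocal,GhiocaMW}. In finite characteristic he proved that $\hh_\phi(x)\geq c\,[K(x):K]^{-e}$, with an exponent $e$ depending on $\phi$, by estimating a single local height. He also showed that the local statement with $e=1$ is false. To our knowledge, \eqref{eq:lehmer} was not known for any non-isotrivial Drinfeld module.

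\medskip

In this paper we prove \eqref{eq:lehmer} for \emph{every Drinfeld module of rank two and finite characteristic} over a global function field; see Theorem \ref{thm:ranktwo}. The exponent of the degree is optimal. For $\F_q[T]$-modules of characteristic $(T)$ one can take $c=q^{-18}$, independently of the module and of the field; see Corollary \ref{cor:uniform}.

In arbitrary rank, we show in Theorem \ref{thm:supersingular} that a single place of supersingular reduction is enough. In these two theorems we obtain in fact the stronger inequality
\[
 \hh_\phi(x)\geq \frac{c}{[K_\phi(x):K_\phi]},
\]
where $K_\phi$ is generated by all the torsion points of order prime to the characteristic. This is a relative bound in the sense of Amoroso and Zannier \cite{AZ}, again without logarithms. We then allow base fields of higher transcendence degree, and prove \eqref{eq:lehmer} for the universal module of every rank in Theorem \ref{thm:universal}. All these results come from a statement on the dynamics of inseparable polynomials, Theorem \ref{thm:main}.

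Our strategy goes back to Dobrowolski, in the determinant form of Cantor and Straus \cite{CS}. A Frobenius congruence makes a Vandermonde determinant highly divisible, while points of small height keep it small. Supersingular reduction serves as a source of such congruences in \cite{Demangos,BG}, and the use of one supersingular prime whose Frobenius is central in a torsion field is an idea of Habegger \cite{Habegger}. The logarithms in the known bounds come from an error term of size $N\log N$ in the estimate for a Vandermonde determinant of order $N$. For dynamical heights this estimate is due to Baker \cite{Baker}, who replaces monomials by products of iterates. Our main observation is that the $n$-th iterate of an inseparable polynomial is a $p^n$-th power. If one forms Baker's products from the $p^n$-th \emph{roots} of the iterates, then the errors form a convergent series, and $N\log N$ drops to $N$. Inseparability also multiplies the strength of a congruence by $p$ at each iteration. Hence a bounded number of iterations at one place overcomes the error term.

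\medskip

The paper is structured as follows. Section \ref{sec:prelim} recalls heights and Drinfeld modules. In Section \ref{sec:disc} we bound discriminants in terms of canonical heights. Section \ref{sec:cong} is devoted to the Frobenius congruence and to its growth along an orbit. The two estimates are combined in Section \ref{sec:lehmer}, and the result is applied to Drinfeld modules in Section \ref{sec:drinfeld}. Section \ref{sec:conclusions} describes the cases which remain open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Heights over Function Fields}

Let $k=\overline{\F}_p$, let $B$ be a normal irreducible projective variety of positive dimension over $k$, with a fixed projective embedding, and let $K=k(B)$. The main case is that of a curve. A global function field $K_0$ is covered by passing to $K=kK_0$: this changes heights at most by a constant factor and does not increase degrees.

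The letter $Z$ denotes a prime divisor of $B$, and $\deg Z$ its degree. On a curve, $Z$ is a point and $\deg Z=1$. We fix an extension of the valuation $v_Z$ to $\Kb$ and put $\log|c|_Z\coloneqq-\deg(Z)\,v_Z(c)$. The product formula
\[
 \sum_Z\log|c|_Z=0
\]
holds for $c\in K^*$, and hence for every $c\in\Kb$ having a power in $K^*$.

Let $x\in\Kb$ have monic minimal polynomial $P\in K[z]$ of degree $D$, and let $Y$ be the set of roots of $P$. We call $Y$ the \textbf{conjugacy class} of $x$. It is an orbit of $\Aut(\Kb/K)$, and each root has multiplicity $D/|Y|$. The \textbf{Weil height} of $x$ is
\[
 h(x)\coloneqq\frac1{|Y|}\sum_Z\sum_{y\in Y}\log^+|y|_Z .
\]
Let $n_Z(P)\geq 0$ be the largest order of a pole along $Z$ of a coefficient of $P$. By Gauss's lemma,
\begin{equation}\label{eq:gauss}
 \frac{D}{|Y|}\sum_{y\in Y}\log^+|y|_Z=n_Z(P)\deg Z .
\end{equation}
In particular, $h(x)\geq 1/D$ for $x\notin k$. When the base field matters we add it as a subscript. If $B$ is a curve and $E/K$ is finite, then $h_E=[E:K]\,h_K$.

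For a smooth closed point $b\in B$, let $(\OO_b,\mm_b)$ be its local ring. The $\mm_b$-adic order defines a valuation $v_b$ on $K$, and we fix an extension of it to $\Kb$. The multiplicity $\mult_b\Gamma$ of an effective divisor $\Gamma$ is the value of $v_b$ on a local equation. It extends linearly to divisors with rational coefficients.

\begin{definition}
A finite nonempty set $\Sigma$ of smooth points of $B$ is \textbf{admissible} if
\[
 \sum_{b\in\Sigma}\mult_b\Gamma\leq\deg\Gamma\qquad\text{for every effective divisor }\Gamma .
\]
\end{definition}

On a curve, every finite nonempty set is admissible. In any dimension a single smooth point is admissible, since the multiplicity of a projective variety at a point is at most its degree.

\subsection{Canonical Heights}

Let $f\in K[z]$ have degree $Q\geq2$, and write $f^n$ for its $n$-th iterate. A point is \textbf{preperiodic} if its forward orbit is finite. The local and global \textbf{canonical heights} are
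\[
 G_Z(z)\coloneqq\lim_{n\to\infty}Q^{-n}\log^+|f^n(z)|_Z,\qquad
 \hh_f(x)\coloneqq\lim_{n\to\infty}Q^{-n}h(f^n(x)).
\]
We use the following standard properties; see \cite[Chapters 3 and 5]{Silverman}. We have $G_Z\geq0$, $G_Z\circ f=Q\,G_Z$ and $\hh_f\circ f=Q\,\hh_f$. If $f$ has integral coefficients and unit leading coefficient at $Z$, then $G_Z=\log^+|\cdot|_Z$. Moreover,
\begin{equation}\label{eq:localglobal}
 \hh_f(x)=\frac1{|Y|}\sum_Z\sum_{y\in Y}G_Z(y).
\end{equation}
Replacing $f$ by an iterate changes neither these heights nor the preperiodic points. Replacing $f(z)$ by $\lambda f(z/\lambda)$ and $x$ by $\lambda x$ does not change the heights either.

\subsection{Skew Polynomials and Drinfeld Modules}

Let $q$ be a power of $p$, and let $K\{\tau\}$ be the skew polynomial ring with $\tau c=c^q\tau$. We identify $\sum c_i\tau^i$ with $\sum c_iz^{q^i}$, so that multiplication becomes composition. Let $A$ be the ring of functions on a smooth projective curve over $\F_q$ which are regular outside one closed point, and put $\deg a\coloneqq\dim_{\F_q}A/aA$. We refer to \cite[Chapter 4]{Goss} for the facts below.

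A \textbf{Drinfeld $A$-module} over $K$ is an $\F_q$-algebra homomorphism $\phi:A\to K\{\tau\}$, $a\mapsto\phi_a$, whose image is not contained in $K$. Its \textbf{rank} is the integer $r\geq1$ with $\deg_\tau\phi_a=r\deg a$. Its \textbf{characteristic} $\pp$ is the ideal of those $a$ for which $\phi_a$ has zero coefficient of $\tau^0$. We always assume that the characteristic is \textbf{finite}, that is, $\pp\neq0$. Then the coefficients of $\tau^0$ lie in $k$.

We fix an element $T\in A$ generating a positive power of $\pp$. The lowest term of $\phi_T$ has $\tau$-degree $r_0\deg T$ for an integer $1\leq r_0\leq r$. This integer is usually called the height of $\phi$; to avoid confusion we call it the \textbf{inseparable rank}. The module is \textbf{supersingular} if $r_0=r$, that is, if $\phi_T$ is a monomial. Note that $\phi_T\in K[z^p]$ in any case.

The set of roots of $\phi_a$ in $\Kb$ is denoted by $\phi[a]$. A point is \textbf{torsion} if it lies in $\phi[a]$ for some $a\neq0$, or equivalently if it is preperiodic for $\phi_T$. The canonical height of $\phi$ is $\hh_\phi\coloneqq\hh_{\phi_T}$. We put
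\[
 K_\phi\coloneqq K\big(\phi[a]: a\in A\setminus\pp\big).
\]

Suppose that $B$ is a curve. We say that $\phi$ has \textbf{good reduction} at $b$ if every $\phi_a$ with $a\neq0$ has coefficients in $\OO_b$ and unit leading coefficient. We say that $\phi$ \textbf{has a supersingular place} if, over some finite extension of $K$, a module $\lambda\phi\lambda^{-1}$ has good and supersingular reduction at some point. We will need the existence of stable models.

\begin{theorem}[{\cite[Section 4.10]{Goss}}]\label{thm:stable}
Let $B$ be a curve and $b\in B$. There is $\lambda\in\Kb^*$ such that $\lambda^{-1}\phi\lambda$ has $v_b$-integral coefficients and reduces to a Drinfeld module of some rank $r'$ with $1\leq r'\leq r$.
\end{theorem}

\section{Discriminants and Inseparable Polynomials}\label{sec:disc}

In this section we bound the discriminant of a finite set in terms of the canonical heights of its elements. We fix a power $m\geq p$ of $p$ and an integer $u\geq2$, and we consider polynomials in $z^m$ of degree $Q=mu$.

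\subsection{The Local Estimate}

Let $\Omega$ be an algebraically closed field of characteristic $p$ with a non-archimedean absolute value. Let $F=z^Q+\sum_{i<Q}c_iz^i\in\Omega[z^m]$, and put
\[
 G(z)\coloneqq\lim_{n\to\infty}Q^{-n}\log^+|F^n(z)|,\qquad
 \rho\coloneqq\max_{i<Q}\frac{\log^+|c_i|}{Q-i},\qquad
 \kappa\coloneqq\frac{(u-1)m}{m-1}\,\rho .
\]

\begin{lemma}\label{lem:basis}
For every $d\geq0$ there is a monic polynomial $R_d\in\Omega[z]$ of degree $d$ such that
\[
 \log|R_d(z)|\leq d\,G(z)+\kappa\qquad\text{for all }z\in\Omega .
\]
\end{lemma}

\begin{proof}
If $\log|z|>\rho$, then $|F(z)|=|z|^Q$, and iterating gives $G(z)=\log|z|$. Hence $\log|z|\leq G(z)+\rho$ for all $z$.

Since $\Omega$ is perfect, a polynomial in $z^m$ is an $m$-th power in $\Omega[z]$. By induction, $F^n$ is the $m^n$-th power of a monic polynomial $g_n$ of degree $u^n$. Indeed, $g_0=z$, and $g_n\circ F$ is a polynomial in $z^m$, so we can take for $g_{n+1}$ its $m$-th root. We obtain
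\[
 \log|g_n(z)|=m^{-n}\log|F^n(z)|\leq m^{-n}\big(Q^nG(z)+\rho\big)=u^nG(z)+m^{-n}\rho .
\]
Write $d=\sum_n d_nu^n$ with $0\leq d_n\leq u-1$, and let $R_d$ be the product of the powers $g_n(z)^{d_n}$. It is monic of degree $d$, and
\[
 \log|R_d(z)|\leq d\,G(z)+(u-1)\rho\sum_{n\geq0}m^{-n}=d\,G(z)+\kappa .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:local}
For distinct $z_1,\ldots,z_N\in\Omega$ we have
\[
 \sum_{i<j}\log|z_i-z_j|\leq(N-1)\sum_{i=1}^NG(z_i)+N\kappa .
\]
\end{proposition}

\begin{proof}
Since $R_d$ is monic of degree $d$, the determinant of $(R_d(z_i))_{0\leq d<N,\,1\leq i\leq N}$ is the Vandermonde determinant of $z_1,\ldots,z_N$. By Lemma \ref{lem:basis} and $G\geq0$, each term in its expansion satisfies the stated bound. We conclude by the ultrametric inequality.
\end{proof}

\begin{remark}\label{rem:carlitz}
Inseparability cannot be dropped. Consider the Carlitz polynomial $\theta z+z^q$ over $\F_q((1/\theta))$, with $\log|\theta|=1$. Its $n$-th iterate has $N=q^n$ roots and derivative $\theta^n$. The function $G$ vanishes at these roots, but $\sum_{i<j}\log|z_i-z_j|=\frac12N\log_qN$.
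\end{remark}

\subsection{The Global Estimate}

Now let $f\in K[z^m]$ have degree $Q=mu$ and leading coefficient $\ell$. Choose $\alpha\in\Kb$ with $\alpha^{Q-1}=\ell$. The polynomial $F(z)\coloneqq\alpha f(z/\alpha)$ is monic. Let $\kappa_Z$ be the constant $\kappa$ attached to $F$ and $|\cdot|_Z$. It depends only on the valuations at $Z$ of the coefficients of $f$, and it vanishes for almost all $Z$. We define
\[
 \kappa_K(f)\coloneqq\sum_Z\kappa_Z .
\]
If $B$ is a curve and $E/K$ is finite, then $\kappa_E(f)=[E:K]\,\kappa_K(f)$.

For a finite set $W\subseteq\Kb$, let $\delta(W)$ be the product of $w-w'$ over all ordered pairs of distinct elements of $W$. If $W$ is a union of conjugacy classes, then $\delta(W)$ is fixed by $\Aut(\Kb/K)$, and so it has a power in $K^*$.

\begin{corollary}\label{cor:global}
Let $W$ be a union of conjugacy classes with $|W|=N$, and let $\cZ$ be a set of prime divisors along which $\ell$ is a unit. Then
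\[
 \frac12\sum_{Z\in\cZ}v_Z(\delta(W))\deg Z\leq(N-1)\sum_{w\in W}\hh_f(w)+N\kappa_K(f).
\]
\end{corollary}

\begin{proof}
Proposition \ref{prop:local}, applied to $F$ and to the points $\alpha w$, gives
\[
 \frac12\log|\delta(W)|_Z+\binom N2\log|\alpha|_Z\leq(N-1)\sum_{w\in W}G_Z(w)+N\kappa_Z .
\]
We sum over $Z\notin\cZ$. By the product formula, the first terms add up to the left-hand side of the claim, and the terms $\log|\alpha|_Z$ add up to zero. On the right we add the nonnegative contributions of the divisors in $\cZ$ and use \eqref{eq:localglobal}.
\end{proof}

\section{Frobenius Congruences}\label{sec:cong}

We now produce a set $W$ whose discriminant is highly divisible. It consists of two conjugacy classes which are congruent at a point where $f$ reduces to the Frobenius map.

\subsection{Frobenius Data}

\begin{definition}\label{def:datum}
Let $Q=mu$, where $m,u\geq p$ are powers of $p$. A \textbf{Frobenius datum} on $B$ consists of a polynomial $f\in K[z^m]$ of degree $Q$, an admissible set $\Sigma$ and a field automorphism $\sigma$ of $K$, with the following properties.
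\begin{enumerate}[label=(F\arabic*)]
 \item For every $b\in\Sigma$ we have $f\in\OO_b[z]$ and $f\equiv z^Q \pmod{\mm_b}$.
 \item The automorphism $\sigma$ acts as $c\mapsto c^Q$ on $k$, it fixes the coefficients of $f$, and all its orbits in $K$ are finite.
 \item It permutes the local rings of the prime divisors, preserving degrees, and $\sigma(\OO_b)=\OO_b$ for every $b\in\Sigma$.
\end{enumerate}
\end{definition}

Since $\OO_b=k\oplus\mm_b$, these properties imply that
\begin{equation}\label{eq:sigma}
 \sigma(c)\equiv c^Q\pmod{\mm_b}\qquad\text{for all } b\in\Sigma,\ c\in\OO_b .
\end{equation}

For the rest of the section we fix a Frobenius datum and an extension of $\sigma$ to $\Kb$. We also fix a point $x\in\Kb$ which is not preperiodic, with minimal polynomial $P$ of degree $D$. Let $Y_n$ be the conjugacy class of $f^n(x)$, and put
\[
 Y_n'\coloneqq\sigma(Y_n),\qquad N_n\coloneqq|Y_n|=|Y_n'| .
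\]
Thus $Y_0'$ is the set of roots of the polynomial $P^\sigma$ obtained by applying $\sigma$ to the coefficients of $P$.

\begin{lemma}\label{lem:orbits}
For every $n\geq0$ the following hold.
\begin{enumerate}
 \item The polynomial $f$ maps $Y_n$ onto $Y_{n+1}$ and $Y_n'$ onto $Y_{n+1}'$. All fibres of these maps have size $N_n/N_{n+1}\leq u$.
 \item Every element of $Y_n\cup Y_n'$ has canonical height $Q^n\hh_f(x)$.
 \item The sets $Y_{n+1}$ and $Y_n'$ are disjoint.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $f$ commutes with $\sigma$ and with $\Aut(\Kb/K)$, and the latter group is transitive on each of the sets considered. This gives surjectivity and fibres of equal size. A polynomial $f(z)-c$ is an $m$-th power, so it has at most $u$ distinct roots. This proves (1). By \eqref{eq:gauss} and (F3), the Weil height is invariant under $\sigma$. Hence so is $\hh_f$, and (2) follows.

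Two conjugacy classes are disjoint or equal. If $Y_{n+1}=Y_n'$, then $f(Y_n)=\sigma(Y_n)$, and so $f^e(Y_n)=\sigma^e(Y_n)$ for all $e\geq1$. By (F2) we can choose $e$ such that $\sigma^e$ fixes the coefficients of $P$. Then $f^e$ maps the finite set $Y_n$ to itself, and $x$ is preperiodic, a contradiction.
\end{proof}

\subsection{Growth of the Congruence}

Let $b\in\Sigma$ be a point with $P\in\OO_b[z]$, and write $v=v_b$. Then also $P^\sigma\in\OO_b[z]$, and all the elements of the sets $Y_n$ and $Y_n'$ are integral over $\OO_b$. For $y\in Y_{n+1}$ we define
\[
 S_n(y)\coloneqq\sum_{y'\in Y_n'}v(y-y').
\]
All the terms of this sum are nonnegative. The first part of the next result is Dobrowolski's congruence, in a form which allows $x$ to be inseparable over $K$. The second part shows that the congruence improves geometrically, even when $f$ identifies some conjugates.

\begin{proposition}\label{prop:growth}
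For every $n\geq0$ and every $y\in Y_{n+1}$ we have
\begin{enumerate}
 \item $S_n(y)\geq\min\{1,\ Q^nN_n/D\}$;
 \item $S_{n+1}(f(y))\geq m\,S_n(y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Write $y=f^n(y_1)$ with $y_1=f(y_0)$ and $y_0\in Y_0$. By (F1) and \eqref{eq:sigma},
\[
 P^\sigma(f(z))\equiv P(z)^Q\pmod{\mm_b\OO_b[z]} .
\]
Evaluating at $y_0$ gives $v(P^\sigma(y_1))\geq1$. Each root of $P^\sigma$ has multiplicity $D/N_0$, and hence $S_0(y_1)\geq N_0/D$.

Let $w,w'$ be $v$-integral. By (F1) we have $v\big(f(w)-f(w')-(w-w')^Q\big)\geq1$. By induction,
\begin{equation}\label{eq:contract}
 v\big(f^n(w)-f^n(w')\big)\geq\min\{1,\ Q^nv(w-w')\}.
\end{equation}
If $Q^nv(y_1-y')\geq1$ for some $y'\in Y_0'$, then by \eqref{eq:contract} one term of $S_n(y)$ is at least $1$. Otherwise, Lemma \ref{lem:orbits}(1) and \eqref{eq:contract} give
\[
 S_n(y)=\frac{N_n}{N_0}\sum_{y'\in Y_0'}v\big(f^n(y_1)-f^n(y')\big)\geq\frac{N_n}{N_0}\,Q^nS_0(y_1)\geq\frac{Q^nN_n}{D}.
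\]

(2) Consider the polynomial
\[
 \Pi(z)\coloneqq\prod_{y''\in Y_{n+1}'}\big(f(z)-y''\big).
\]
Its coefficients are $v$-integral and its leading coefficient is a unit, so all its roots are $v$-integral. It is a polynomial in $z^m$, so every root has multiplicity at least $m$. Finally, it vanishes on $Y_n'$. Therefore
\[
 S_{n+1}(f(y))=v(\Pi(y))\geq m\sum_{y'\in Y_n'}v(y-y')=m\,S_n(y).\qedhere
\]
\end{proof}

\section{A Lehmer Inequality for Inseparable Polynomials}\label{sec:lehmer}

We are ready to compare the two estimates. The dependence on $|\Sigma|$ in the next statement is what will give bounds over infinite extensions.

\begin{theorem}\label{thm:main}
Let $(f,\Sigma,\sigma)$ be a Frobenius datum, let $t=|\Sigma|$, and let $j\geq0$ be an integer such that
\[
 m^j\geq2(u+1)\Big(1+\frac{\kappa_K(f)}{t}\Big).
\]
Then every $x\in\Kb$ which is not preperiodic for $f$ satisfies
\[
 \hh_f(x)\geq\frac{t}{(Q+1)\,Q^{j+1}\,[K(x):K]} .
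\]
\end{theorem}

\begin{proof}
We keep the notation of Section \ref{sec:cong}, and we let $\Sigma_0\coloneqq\{b\in\Sigma: P\in\OO_b[z]\}$. We distinguish two cases.

\medskip
\noindent\textbf{Case I: $|\Sigma_0|\leq t/2$.}
Let $\Gamma\coloneqq\sum n_Z(P)Z$, where the sum is over the prime divisors meeting $\Sigma$. For these divisors we have $G_Z=\log^+|\cdot|_Z$ by (F1). Hence \eqref{eq:gauss} and \eqref{eq:localglobal} give $D\,\hh_f(x)\geq\deg\Gamma$. If $b\in\Sigma\setminus\Sigma_0$, then some coefficient of $P$ has a pole along a divisor through $b$, because $\OO_b$ is normal. Thus $\mult_b\Gamma\geq1$. Since $\Sigma$ is admissible, we obtain $D\,\hh_f(x)\geq t/2$, which implies the claim.

\medskip
\noindent\textbf{Case II: $|\Sigma_0|>t/2$.}
Let $n_0\geq0$ be the least integer with $Q^{n_0}N_{n_0}\geq D$. We have $Q^{n_0}N_{n_0}\leq QD$. This is clear if $n_0=0$, and otherwise it follows from $N_{n_0}\leq N_{n_0-1}$ and from the minimality of $n_0$. Put $n\coloneqq n_0+j$. Then
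\begin{equation}\label{eq:cost}
 Q^nN_n\leq Q^{j+1}D .
\end{equation}
Let $b\in\Sigma_0$. By Proposition \ref{prop:growth}(1) we have $S_{n_0}\geq1$ on $Y_{n_0+1}$. Applying Proposition \ref{prop:growth}(2) $j$ times, we get $S_n\geq m^j$ on $Y_{n+1}$.

Let $W\coloneqq Y_n'\cup Y_{n+1}$, $N\coloneqq|W|$ and $\delta\coloneqq\delta(W)$. By Lemma \ref{lem:orbits} the union is disjoint, and $N=N_n+N_{n+1}\leq(u+1)N_{n+1}$. All factors of $\delta$ are integral over $\OO_b$. Keeping only those which involve both classes, we find
\[
 \frac12\,v_b(\delta)\geq\sum_{y\in Y_{n+1}}S_n(y)\geq N_{n+1}m^j\geq\frac{Nm^j}{u+1}.
\]

Let $\cZ$ be the set of prime divisors meeting $\Sigma_0$, and let $\Gamma\coloneqq\sum_{Z\in\cZ}v_Z(\delta)Z$. Some power of $\delta$ lies in $K$. For each $b\in\Sigma_0$ this power is integral over $\OO_b$, and so it belongs to $\OO_b$. Hence $\Gamma$ is an effective divisor with rational coefficients, and $\mult_b\Gamma=v_b(\delta)$ for $b\in\Sigma_0$. Since $\Sigma$ is admissible,
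\begin{equation}\label{eq:lower}
 \frac12\deg\Gamma\geq\frac t2\cdot\frac{Nm^j}{u+1}\geq N\big(t+\kappa_K(f)\big).
\end{equation}
On the other hand, Lemma \ref{lem:orbits}(2) and \eqref{eq:cost} give
\[
 \sum_{w\in W}\hh_f(w)=\big(Q^nN_n+Q^{n+1}N_{n+1}\big)\hh_f(x)\leq(Q+1)Q^{j+1}D\,\hh_f(x).
\]
The leading coefficient of $f$ is a unit along every $Z\in\cZ$. Therefore, by Corollary \ref{cor:global},
\begin{equation}\label{eq:upper}
 \frac12\deg\Gamma\leq N(Q+1)Q^{j+1}D\,\hh_f(x)+N\kappa_K(f).
\end{equation}
Comparing \eqref{eq:lower} and \eqref{eq:upper} concludes the proof.
\end{proof}

In order to apply the theorem, we normalize the reduction by passing to an iterate.

\begin{lemma}\label{lem:iterate}
Let $\F_{q_0}\subseteq k$, and let $g=cz^{p^e}+c'\in\F_{q_0}[z]$ with $c\neq0$ and $e\geq1$. Then some iterate of $g$ equals $z^Q$, where $Q\geq p^2$ is a power of $q_0$.
\end{lemma}

\begin{proof}
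Some iterate has the form $L(z^{Q_1})$, where $Q_1\geq p^2$ is a power of $q_0$ and $L$ is an invertible affine map over $\F_{q_0}$. The maps $L$ and $z^{Q_1}$ commute, and $L$ has finite order.
\end{proof}

\begin{corollary}\label{cor:dynamical}
Let $f\in K[z^p]$ have degree $p^e$, with $e\geq1$. Suppose that, at some smooth point $b\in B$, the coefficients of $f$ are regular and $f$ reduces to $cz^{p^e}+c'$ with $c\neq0$. Then there is a constant $c_f>0$ such that
\[
 \hh_f(x)\geq\frac{c_f}{[K(x):K]}\qquad\text{for every }x\in\Kb\text{ which is not preperiodic.}
\]
\end{corollary}

\begin{proof}
The variety $B$, its embedding, the point $b$ and the polynomial $f$ are defined over some finite field $\F_{q_0}$. Thus $K=k\otimes_{\F_{q_0}}K_0$ with $f\in K_0[z]$. By Lemma \ref{lem:iterate} we may assume that $f\equiv z^Q\pmod{\mm_b}$, where $Q=\deg f\geq p^2$ is a power of $q_0$. Let $\sigma$ be the identity on $K_0$ and the $Q$-th power map on $k$. Then $(f,\{b\},\sigma)$ is a Frobenius datum with $m=p$, and Theorem \ref{thm:main} applies.
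\end{proof}

\begin{remark}\label{rem:sharp}
The exponent of the degree cannot be improved. If $x_0\in K$ is not preperiodic and $f^n(x_n)=x_0$, then $[K(x_n):K]\leq(\deg f)^n$ and $\hh_f(x_n)=(\deg f)^{-n}\hh_f(x_0)$.
\end{remark}

\section{Lehmer's Conjecture for Drinfeld Modules}\label{sec:drinfeld}

In this section we apply Theorem \ref{thm:main} to the polynomial $\phi_T$. In the first two subsections, $B$ is a curve.

\subsection{Modules with a Supersingular Place}

\begin{theorem}\label{thm:supersingular}
Let $\phi$ be a Drinfeld $A$-module of finite characteristic over $K$ which has a supersingular place. Then there is a constant $c>0$ such that, for every non-torsion point $x\in\Kb$,
\begin{equation}\label{eq:relative}
 \hh_\phi(x)\geq\frac{c}{[K_\phi(x):K_\phi]}\geq\frac{c}{[K(x):K]} .
\end{equation}
\end{theorem}

\begin{proof}
Replace $K$ by a finite extension, and $(\phi,x)$ by $(\lambda\phi\lambda^{-1},\lambda x)$ with $\lambda$ in this extension. This multiplies heights by a constant and does not increase the degree of $x$ over $K_\phi$. Hence we may assume that $\phi$ has good and supersingular reduction at a point $b\in B$.

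Choose a finite field $\F_{q_0}$ over which $B$, $b$ and $\phi$ are defined, and let $K_0\subseteq K$ be the corresponding global function field. By Lemma \ref{lem:iterate}, some iterate $f$ of $\phi_T$ satisfies $f\equiv z^Q\pmod{\mm_b}$, where $Q=\deg f\geq p^2$ is a power of $q_0$. We take $m=p$.

Given $x$, choose $a\in A\setminus\pp$ such that the field $E\coloneqq K(\phi[a])$ satisfies $[E(x):E]=[K_\phi(x):K_\phi]$. The polynomial $\phi_a$ has unit leading coefficient at $b$, and its derivative is a nonzero constant. Therefore $E/K_0$ is Galois and unramified at $b$, and distinct elements of $\phi[a]$ have distinct reductions at every point above $b$. Let $\Sigma$ be the set of points above $b$ on the curve with function field $E$. Then $|\Sigma|=[E:K]$.

For $b'\in\Sigma$, let $\sigma_{b'}\in\Gal(E/K_0)$ be the element of the decomposition group of $b'$ which induces the $Q$-th power map on the residue field $k$. If $\xi\in\phi[a]$, then both $\sigma_{b'}(\xi)$ and $f(\xi)$ belong to $\phi[a]$ and are congruent to $\xi^Q$ at $b'$. Hence $\sigma_{b'}(\xi)=f(\xi)$. Since $E$ is generated over $K_0$ by $k$ and $\phi[a]$, the automorphism $\sigma\coloneqq\sigma_{b'}$ does not depend on $b'$. In particular it fixes every point of $\Sigma$, and $(f,\Sigma,\sigma)$ is a Frobenius datum over $E$.

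We have $\kappa_E(f)/|\Sigma|=\kappa_K(f)$. Thus the integer $j$ in Theorem \ref{thm:main} can be chosen independently of $E$ and $x$. The canonical height over $E$ is $[E:K]\,\hh_\phi$, so the theorem gives \eqref{eq:relative} with $c=(Q+1)^{-1}Q^{-j-1}$.
\end{proof}

\begin{example}
For any $1\leq i<r$ and any nonconstant $g\in K$, the $\F_q[T]$-module given by $\phi_T=g\tau^i+\tau^r$ has supersingular reduction at the zeros of $g$. Hence Theorem \ref{thm:supersingular} applies to modules of every rank.
\end{example}

\subsection{Modules of Rank Two}

In rank two no hypothesis on the reduction is needed. The reason is the classical fact that the Hasse invariant of a nonconstant family must vanish somewhere. We include the argument.

\begin{proposition}\label{prop:hasse}
Let $\phi$ have finite characteristic, rank $r$ and inseparable rank $r_0\geq r-1$. Suppose that $\phi_T$ is monic. Then either all the $\phi_a$ have coefficients in $k$, or $\phi$ has good and supersingular reduction at some point of $B$.
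\end{proposition}

\begin{proof}
Let $d=\deg T$, and let $g\tau^{r_0d}$ be the lowest term of $\phi_T$. We claim that at every point $b$ either $\phi$ has good reduction or $g$ has a pole.

Take $\lambda$ and $r'$ as in Theorem \ref{thm:stable}. The leading and lowest coefficients of $\lambda^{-1}\phi_T\lambda$ are $\lambda^{q^{rd}-1}$ and $g\lambda^{q^{r_0d}-1}$. If $r'=r$, then $\lambda$ is a unit, and $\phi$ has good reduction. If $r'<r$, then $v_b(\lambda)>0$. The reduced module has characteristic $\pp$, and its inseparable rank $r_0'$ satisfies
\[
 r-1\leq r_0\leq r_0'\leq r'\leq r-1 .
\]
Hence $r_0'=r_0$, which means that $g\lambda^{q^{r_0d}-1}$ is a unit. Thus $g$ has a pole at $b$, and the claim is proved.

If $g\in k$, then $\phi$ has good reduction everywhere, and all its coefficients are constant. Otherwise $g$ has a zero $b$. The module has good reduction at $b$, and the inseparable rank of the reduction is larger than $r_0$. It is therefore equal to $r$.
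\end{proof}

\begin{theorem}\label{thm:ranktwo}
Let $\phi$ be a Drinfeld $A$-module of finite characteristic over $K$, of rank at most two or, more generally, with $r_0\geq r-1$. Then there is a constant $c>0$ such that \eqref{eq:relative} holds for every non-torsion point. In particular, Lehmer's conjecture \eqref{eq:lehmer} holds for $\phi$.
\end{theorem}

\begin{proof}
Since $r_0\geq1$, a module of rank at most two satisfies $r_0\geq r-1$. As in the proof of Theorem \ref{thm:supersingular}, we may extend $K$ and conjugate $\phi$, and so we may assume that $\phi_T$ is monic. If all the coefficients are constant, then $\hh_\phi=h$, the torsion points are the elements of $k$, and $K_\phi=K$. In this case \eqref{eq:relative} holds with $c=1$ by \eqref{eq:gauss}. Otherwise we conclude by Proposition \ref{prop:hasse} and Theorem \ref{thm:supersingular}.
\end{proof}

\subsection{The Universal Module and Explicit Constants}

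Now let $A=\F_q[T]$ and $\pp=(T)$. Over an algebraically closed field, every Drinfeld module of rank $r\geq2$ and characteristic $(T)$ is isomorphic to a specialization of the \textbf{universal module}
\[
 \Phi_T\coloneqq s_1\tau+\cdots+s_{r-1}\tau^{r-1}+\tau^r .
\]
It is defined over the rational function field $K=k(s_1,\ldots,s_{r-1})$, and we take heights with respect to $B=\PP^{r-1}$.

\begin{theorem}\label{thm:universal}
For every $r\geq2$ and every non-torsion point $x\in\Kb$ of the universal module,
\[
 \hh_\Phi(x)\geq\frac{q^{-r(r+6)}}{[K(x):K]} .
\]
\end{theorem}

\begin{proof}
Let $f=\Phi_T$, $m=q$, $u=q^{r-1}$ and $Q=q^r$. Let $\Sigma$ consist of the origin, and let $\sigma$ fix the $s_i$ and act as the $Q$-th power map on $k$. This is a Frobenius datum with $t=1$. Only the hyperplane at infinity contributes to $\kappa_K(f)$. There we have $\log|s_i|=1$, and so $\rho=1/(q^r-q^{r-1})$. Hence
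\[
 \kappa_K(f)=\frac{(u-1)q}{q-1}\cdot\frac1{u(q-1)}<2 .
\]
Since $6(u+1)\leq9u\leq q^{r+3}$, we can take $j=r+3$ in Theorem \ref{thm:main}. Finally, $(Q+1)Q^{r+4}\leq Q^{r+6}$.
\end{proof}

In rank two the base of the universal module is a curve, and we obtain a constant which is independent of the module.

\begin{corollary}\label{cor:uniform}
Let $K$ be the function field of a curve over $k$, and let $\phi_T=g\tau+\Delta\tau^2$ with $g\in K$ and $\Delta\in K^*$. Then every non-torsion point $x\in\Kb$ satisfies
\[
 \hh_\phi(x)\geq\frac{q^{-18}}{[K(x):K]} .
\]
\end{corollary}

\begin{proof}
Choose $\lambda$ with $\lambda^{q^2-1}=\Delta$, and let $E\coloneqq K(x,\lambda)$. Then $\lambda\phi_T\lambda^{-1}=s\tau+\tau^2$ with $s=g\lambda^{1-q}\in E$. The canonical height over $E$ of the point $\lambda x$ for this module is $H\coloneqq[E:K]\,\hh_\phi(x)$.

If $s\in k$, then $H=h_E(\lambda x)\geq1$. Otherwise $E$ is a finite extension of $k(s)$ containing $\lambda x$. Theorem \ref{thm:universal} with $r=2$ then gives
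\[
 H=[E:k(s)]\,\hh_\Phi(\lambda x)\geq q^{-16}\,\frac{[E:k(s)]}{[k(s,\lambda x):k(s)]}\geq q^{-16}.
\]
The claim follows from $[E:K]\leq q^2\,[K(x):K]$.
\end{proof}

\section{Conclusions and Future Work}\label{sec:conclusions}

We have proved Lehmer's conjecture for Drinfeld modules of finite characteristic in three situations: in rank at most two, in every rank in the presence of a supersingular place, and for the universal module of characteristic $(T)$. The proofs rest on two consequences of inseparability. The error term in the discriminant estimate is linear in the number of points, and Frobenius congruences grow geometrically along orbits.

We have not settled the whole conjecture. In rank at least three, a family over a curve can avoid the supersingular locus. An example is
\[
 \phi_T=s\tau+(s+1)\tau^2+\tau^3
\]
over $\F_q(s)$. Corollary \ref{cor:global} still holds for this module, but no reduction of an iterate of $\phi_T$ is a Frobenius map, and we do not know a substitute for Proposition \ref{prop:growth}. In generic characteristic the obstacle is different. By Remark \ref{rem:carlitz}, the term $N\log N$ is really present in the local estimate, and \eqref{eq:lehmer} remains open even for the Carlitz module.

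\end{document}
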